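\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\def\H{\mathcal H}
\def\R{\mathbb R}
\def\T{\mathcal T}
\def\A{\mathcal A}
\def\e{\varepsilon}
\def\vphi{\varphi}
\def\pa{\partial}
\newcommand{\cc}{\subset\subset}
\newcommand{\exc}{\mathbf e}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Div}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[The singular set in the anisotropic Plateau problem]{The singular set in the anisotropic Plateau problem for partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

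\begin{abstract}
We determine how large the singular set can be for a $d$-dimensional film in $\R^{d+1}$ which separates finitely many phases and minimizes an anisotropic energy, each interface having its own surface tension. Under a natural ellipticity condition, the film is smooth outside a set of Assouad dimension less than $d$. Conversely, every compact set of Assouad dimension less than $d$ is, up to a countable union of $(d-1)$-simplices, the singular set of a minimizer. The surface tensions in these examples are real analytic, uniformly convex norms which do not depend on the position and satisfy the strict triangle inequalities. For each $s<d$ we also find tensions and a polyhedral boundary datum such that every solution has a singular set of Hausdorff dimension at least $s$. Thus the bound $d-1$, valid for the area, fails already in $\R^2$ and $\R^3$.
\end{abstract}

\maketitle

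\section{Introduction}

The formulations of Plateau's problem in terms of sets are designed to allow the singularities seen in soap films, where several sheets meet along a junction. By Taylor's theorem \cite{Taylor}, the junctions of a soap film in $\R^3$ are curves. In general dimension, De Philippis, De Rosa and Ghiraldin \cite{DDG}, extending the direct method of \cite{DGM}, produced $d$-dimensional sets of least area in any codimension and showed that their singular set has dimension at most $d-1$.

The proof of this bound depends on the monotonicity formula, which is essentially available only for the area \cite{Allard}. For anisotropic energies the existence theory survives, see \cite{Almgren68,DDG2}, but the regularity theory of Almgren \cite{Almgren68,Almgren76} only gives that the singular set is $\H^d$-negligible. It is natural to ask where, between $d-1$ and $d$, the truth lies.

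We answer this question for films of codimension one which separate finitely many phases, each pair of phases having its own surface tension. This is the usual model for immiscible fluids and for the grain boundaries of a polycrystal, see \cite{AB,LM,White}. Several special cases are understood. With two phases there are no junctions, and the singular set is $\H^{d-2}$-negligible \cite{SSA}. For isotropic tensions satisfying the strict triangle inequalities, the elimination property of White and Leonardi \cite{White,Leonardi} and the monotonicity formula lead to the bound $d-1$; in the plane the junctions are isolated \cite{Morgan}. For suitable multiples of one elliptic integrand, regularity almost everywhere goes back to \cite{Almgren76}. For general anisotropic tensions we are aware neither of a regularity theorem, nor of an example whose singular set has dimension larger than $d-1$. We provide both, and the two results match.

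\medskip

Let us fix the setting. Throughout, $n\ge2$ and $d=n-1$. A \emph{partition} of an open set $\Omega\subset\R^n$ is a function $u\in BV_{\rm loc}(\Omega;\{1,\dots,N\})$. Its phases are the sets $E_k=\{u=k\}$ and its interfaces are $\Gamma_{kl}=\pa^*E_k\cap\pa^*E_l$, with unit normal $\nu$ pointing from $E_k$ to $E_l$. We write $J_u$ for the union of the interfaces and $K_u$ for the support of $\H^d\res J_u$ in $\Omega$. Given norms $\vphi_{kl}=\vphi_{lk}$ on $\R^n$, the energy of $u$ in a Borel set $A$ is
\[
\Phi(u,A)=\sum_{k<l}\int_{\Gamma_{kl}\cap A}\vphi_{kl}(\nu)\,d\H^d .
\]
The Wulff shape of $\vphi_{kl}$ is $W_{kl}=\{w: w\cdot\nu\le\vphi_{kl}(\nu)\text{ for all }\nu\}$.

\begin{definition}[Elliptic systems]\label{d:ell}
The norms $(\vphi_{kl})$ form an \emph{elliptic system of surface tensions} if:
\begin{itemize}
\item[(i)] each $\vphi_{kl}$ is smooth away from $0$, and $D^2\vphi_{kl}(\nu)$ is positive definite on $\nu^\perp$;
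\item[(ii)] for all $i\ne j$ and $w\in W_{ij}$ there are $V_1,\dots,V_N\in\R^n$ such that $V_j-V_i=w$ and $V_l-V_k$ is interior to $W_{kl}$ for every other pair $\{k,l\}$.
\end{itemize}
\end{definition}

\begin{remark}\label{r:ell}
Condition (ii) is the strict form of the joint convexity of Ambrosio and Braides, which makes $\Phi$ lower semicontinuous, see \cite{AB} and \cite[Section 5.3]{AFP}. It implies the strict triangle inequalities $\vphi_{ij}<\vphi_{ik}+\vphi_{kj}$, and it is equivalent to them if $N=3$. It is also equivalent to them if $\vphi_{kl}=\sigma_{kl}\vphi$ for one norm $\vphi$: with $\sigma_{kk}=0$, take $V_k=(\sigma_{ik}-\sigma_{jk})w/(2\sigma_{ij})$. For isotropic tensions we therefore recover the assumption of \cite{White,Leonardi}.
\end{remark}

\begin{definition}[Minimizers]
A partition $u$ is a \emph{minimizer} in $\Omega$ if $\Phi(u,U)\le\Phi(v,U)$ whenever $U$ is open and $\{u\ne v\}\cc U\cc\Omega$. A point of $K_u$ is \emph{regular} if in a neighborhood of it there are only two phases and $K_u$ is a smooth hypersurface. The other points of $K_u$ form the relatively closed set $\Sing(u)$.
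\end{definition}

The right measure of size turns out to be the Assouad dimension. For a set $\Sigma\subset\R^n$, $\dim_A\Sigma$ is the infimum of the numbers $s\ge 0$ for which there is $C_0$ such that
\begin{equation}\label{assouad}
\text{$\Sigma\cap B_{x,R}$ is covered by $C_0(R/r)^s$ balls of radius $r$}\qquad\forall\,x\in\R^n,\ 0<r\le R .
\end{equation}
It is at least as large as the Hausdorff and Minkowski dimensions.

\begin{theorem}\label{t:reg}
For every elliptic system of surface tensions there is $\delta>0$ with the following property. If $u$ is a minimizer in $\Omega$, every compact subset of $\Sing(u)$ has Assouad dimension at most $d-\delta$.
\end{theorem}

Our main result is the converse.

\begin{theorem}\label{t:main}
Let $\Sigma\subset\R^n$ be a nonempty compact set satisfying \eqref{assouad} with $s<d$. There are an elliptic system of real analytic surface tensions, depending only on $n$, $s$ and $C_0$, and a minimizer $u$ in $\R^n$ such that:
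\begin{itemize}
\item[(a)] $u$ is constant on each simplex of a locally finite triangulation of $\R^n\setminus\Sigma$;
\item[(b)] $\Sing(u)$ is the union of $\Sigma$ and of the $(d-1)$-skeleton of this triangulation.
\end{itemize}
Consequently, a compact set $\Sigma$ is contained in the singular set of a minimizer for some elliptic system if and only if $\dim_A\Sigma<d$.
\end{theorem}

For instance, every compact subset of the plane of Assouad dimension less than $1$ is the set of accumulation points of the junctions of a minimizing network. In $\R^3$ the singular set can have any Hausdorff dimension in $[1,2)$.

One might still hope that for given boundary values some solution is better behaved. Given a partition $u_0$ of $\R^n$, consider Plateau's problem
\begin{equation}\label{plateau}
\min\big\{\Phi(v,\overline{B_1}) : v\text{ is a partition of }\R^n,\ v=u_0\text{ outside }B_1\big\},
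\end{equation}
which has solutions by Remark \ref{r:ell}.

\begin{theorem}\label{t:every}
For every $s<d$ there are an elliptic system of real analytic surface tensions and a partition $u_0$, locally polyhedral in a neighborhood of $\R^n\setminus B_1$, such that every solution $v$ of \eqref{plateau} satisfies $\dim_\H(\Sing(v)\cap B_1)\ge s$.
\end{theorem}

The examples use many phases, with no bound on their number as $s\uparrow d$, and tensions which are not proportional to each other. We do not decide whether the bound $d-1$ holds when all interfaces carry the same anisotropic tension.

\medskip

Fractal singular sets were constructed by Simon \cite{Simon} for stable minimal hypersurfaces, and by Liu \cite{Liu} for area minimizing currents of higher codimension. In those works the set is encoded in a smooth ambient metric, and its dimension stays within the classical bounds. Here the energy is invariant under translations and the classical bound is exceeded. In the parallel theory of quasiconvex integrals, the singular set has less than full dimension \cite{KM,DKMS}, and a singular minimizer in two dimensions was recently found in \cite{GT}.

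The proof of Theorem \ref{t:reg} follows the excess decay scheme of De Giorgi and Almgren. We do not remove the extra phases first, as is done in \cite{Leonardi}. Instead we count their interfaces in the excess, and they disappear as a consequence of the decay. The dimension estimate then comes from porosity, as in \cite{KM,DF}.

For Theorem \ref{t:main} we choose the partition first and the energy afterwards. On a Whitney triangulation of $\R^n\setminus\Sigma$ we construct bounded, piecewise constant vector fields whose normal component jumps by one across the faces. This is a discrete dual form of the $L^1$ Hardy inequality, whose relation with the size of $\Sigma$ was studied in \cite{KZ}. Rounding these fields leaves finitely many types of simplices, which become the phases. One of the fields becomes a paired calibration in the sense of Lawlor and Morgan \cite{LM}, and the others give the room needed to make the tensions elliptic. Theorem \ref{t:every} follows from a rigidity property of the partitions calibrated by the same field.

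Section \ref{s:prel} collects the preliminaries. Theorem \ref{t:reg} is proved in Section \ref{s:reg}, and Theorems \ref{t:main} and \ref{t:every} in Section \ref{s:ex}.

\section{Notation and preliminaries}\label{s:prel}

We write $B_{x,r}$ for open balls in $\R^n$ and $D_{x,r}$ for open balls in $\R^d$, omitting the center when it is $0$. The Lebesgue measure of $A$ is $|A|$. A \emph{homothety} is a map $x\mapsto tx+b$ with $t>0$. We use the standard theory of $BV$ functions, including slicing and Caccioppoli partitions, for which we refer to \cite{AFP}.

A \emph{calibration} is a family $V=(V_1,\dots,V_N)$ of vectors with $V_l-V_k\in W_{kl}$ for all $k\ne l$. If $V_u$ denotes the field $x\mapsto V_{u(x)}$, the measure
\[
\mu_{u,V}:=\Phi(u,\cdot)-\Div V_u=\sum_{k<l}\big(\vphi_{kl}(\nu)-(V_l-V_k)\cdot\nu\big)\,\H^d\res\Gamma_{kl}
\]
is nonnegative, and
\begin{equation}\label{null}
\Phi(u,U)-\Phi(v,U)=\mu_{u,V}(U)-\mu_{v,V}(U)\qquad\text{if }\{u\ne v\}\cc U\cc\Omega .
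\end{equation}
We say that $V$ has \emph{margin} $c$ off the pair $\{i,j\}$ if $(V_l-V_k)\cdot\nu\le\vphi_{kl}(\nu)-c|\nu|$ for all $\nu$ and all other pairs $\{k,l\}$. Moving $V_j$ by a distance $t$ lowers the margin by at most $t$. Since $W_{ij}$ is compact, the families in Definition \ref{d:ell}(ii) can thus be chosen with a uniform margin $c_0>0$.

\begin{lemma}\label{l:dens}
There are $\e_0,C>0$, depending only on the tensions, such that the following holds for every minimizer $u$ in $B_{x,r}$. If $|B_{x,r}\setminus E_k|\le\e_0r^n$, then $u=k$ a.e.\ in $B_{x,r/2}$. If $x\in K_u$, then
\begin{equation}\label{ahlfors}
C^{-1}r^d\le\H^d(J_u\cap B_{x,r})\le Cr^d .
\end{equation}
In particular $\H^d(K_u\setminus J_u)=0$.
\end{lemma}

\begin{proof}
Let $m(t)=|B_{x,t}\setminus E_k|$. Replacing $u$ by $k$ in $B_{x,t}$ gives $\H^d(J_u\cap B_{x,t})\le Cm'(t)$ for a.e.\ $t<r$, whence the upper bound. The isoperimetric inequality yields $m^{d/n}\le Cm'$, and the first claim follows by integration. If $x\in K_u$, the lower bound is then the relative isoperimetric inequality for the largest phase in $B_{x,r}$.
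\end{proof}

We turn to triangulations. From now on \emph{simplex} means closed $n$-simplex, and a \emph{face} of a simplex is a $d$-dimensional face. Two simplices \emph{touch} if they intersect. They are \emph{adjacent} if they share exactly one face, and then $\nu_{TT'}$ is the unit normal to this face pointing from $T$ to $T'$. A \emph{chain} of $q$ steps is a sequence $T_0,\dots,T_q$ of consecutively adjacent simplices. Property (b) below is of the kind proved by Edelsbrunner \cite{Edels} for Delaunay complexes.

\begin{lemma}\label{l:tri}
For every nonempty compact $\Sigma\subset\R^n$ there is a locally finite triangulation $\T$ of $\R^n\setminus\Sigma$ such that:
\begin{itemize}
\item[(a)] up to homotheties its simplices belong to a finite list depending only on $n$, and $2\diam T\le\dist(x,\Sigma)\le C(n)\diam T$ for $x\in T\in\T$;
\item[(b)] if $e\in\R^n$ and a chain satisfies $\nu_{T_aT_{a+1}}\cdot e>0$ for all $a$, its simplices are distinct.
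\end{itemize}
\end{lemma}

\begin{proof}
Call Whitney cubes the maximal closed dyadic $n$-cubes $Q$ with $\dist(Q,\Sigma)\ge2\diam Q$. Touching Whitney cubes have comparable sizes. Say that a dyadic cube of any positive dimension is \emph{divided} if it is a face, proper or not, of a dyadic $n$-cube which strictly contains a Whitney cube. We triangulate each Whitney cube by the following recursive rule. A divided cube is split into its dyadic children, and these are triangulated. Any other cube is triangulated as the cone from its center over its triangulated facets.

The faces of positive dimension of a divided cube are divided, so the triangulations agree on the intersections of Whitney cubes. The recursion stops after a number of steps bounded in terms of $n$. This gives (a).

The simplices arise from large cubes $[-2^k,2^k]^n$ by successive subdivisions of convex polytopes. Each polytope is the join of a cube with some centers chosen earlier, and it is subdivided by cutting the cube into its children or into the pyramids over its facets. The pieces are the maximal domains of affinity of a convex piecewise affine function. Indeed, on the cube one can take the $\ell^1$ or the $\ell^\infty$ distance from the center, and one extends it to the join homogeneously, with value $0$ at the earlier centers.

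Suppose that a chain as in (b) is closed. Take a smallest polytope of the construction containing it, and let $g$ be the corresponding convex function. Along the chain $\nabla g\cdot e$ never decreases, and it increases strictly when the chain passes from one piece to another. This happens at least once, a contradiction.
\end{proof}

By (a), touching simplices have comparable diameters, and each simplex touches at most $C(n)$ others.

\begin{lemma}\label{l:chain}
Assume \eqref{assouad} with $s<d$. With constants depending only on $n,s,C_0$, and in (c) on $L$, we have:
\begin{itemize}
\item[(a)] $\sum_{T\subset B_{x,R}}(\diam T)^d\le CR^d$ for every ball;
\item[(b)] if $r>0$ and $r\ge\dist(x,\Sigma)$, there is $T\subset B_{x,r}$ with $\diam T\ge cr$;
\item[(c)] two simplices of diameter at least $r$, contained in a ball of radius $Lr$, are joined by a chain of at most $C(L)$ steps.
\end{itemize}
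\end{lemma}

\begin{proof}
The simplices in $B_{x,R}$ with diameter in $(r/2,r]$ lie within distance $Cr$ of $\Sigma$, so there are at most $C(R/r)^s$ of them. Summing over dyadic $r$ gives (a).

The points of $B_{x,r/4}$ within distance $tr$ of $\Sigma$ have volume at most $Ct^{n-s}r^n$. Hence some point of this ball has distance at least $cr$ from $\Sigma$, and a simplex containing it satisfies (b).

For (c), let $x\neq y$ be the two barycenters. Consider the segments $[x+z,y+z]$ with $z\perp y-x$ and $|z|<r$. Those which come within distance $tr$ of $\Sigma$ correspond to a set of $z$ of $\H^d$-measure at most $C(L/t)^s(tr)^d$. Since $s<d$, for a small $t=t(L)$ some segment does not. The broken line through $x,x+z,y+z,y$ then has length at most $CLr$ and stays at distance at least $tr$ from $\Sigma$, so it meets at most $C(L)$ simplices. After a small perturbation it avoids the $(d-1)$-skeleton and yields the chain.
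\end{proof}

\section{Proof of Theorem \ref{t:reg}}\label{s:reg}

In this section the constants depend only on $n$ and on the tensions. For $i\ne j$ and a unit vector $e$ set
\begin{gather*}
\mathcal E_{ij}(u,e,A)=\int_{\Gamma_{ij}\cap A}|\nu-e|^2\,d\H^d+\H^d\big((J_u\setminus\Gamma_{ij})\cap A\big),\\
\exc_{ij}(u,x,r)=r^{-d}\min_{|e|=1}\mathcal E_{ij}(u,e,B_{x,r}).
\end{gather*}
For unit vectors $\nu$, Definition \ref{d:ell}(i) shows that $\vphi_{ij}(\nu)-D\vphi_{ij}(e)\cdot\nu$ is comparable to $|\nu-e|^2$. Therefore, if $V_j-V_i=D\vphi_{ij}(e)$ and $V$ has margin $c_0/2$ off $\{i,j\}$, then
\begin{equation}\label{compar}
C^{-1}\mathcal E_{ij}(u,e,\cdot)\le\mu_{u,V}\le C\,\mathcal E_{ij}(u,e,\cdot).
\end{equation}

\begin{lemma}\label{l:decay}
There are $\theta,\e_*\in(0,1)$ such that, if $u$ is a minimizer in $B_{x,r}$, $x\in K_u$ and $\exc_{ij}(u,x,r)\le\e_*$, then $\exc_{ij}(u,x,\theta r)\le\frac12\exc_{ij}(u,x,r)$.
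\end{lemma}

\begin{proof}
The case of zero excess is trivial. Let $u_h$ be minimizers in $B_1$ with $0\in K_{u_h}$ and $0<\e_h:=\exc_{ij}(u_h,0,1)\to0$. It suffices to show that along a subsequence
\begin{equation}\label{goal}
\limsup_h\e_h^{-1}\exc_{ij}(u_h,0,\theta)\le C\theta^2\qquad\forall\,\theta<1/16 .
\end{equation}
We rotate $u_h$ so that the optimal vector is $e_n$. We may assume that the rotated tensions $\vphi^h_{kl}$ converge smoothly away from $0$.

\medskip

\noindent{\it Step one}: We project the problem onto $\R^d$. A subsequence of $(u_h)$ converges in $L^1$. In the limit, each phase other than $i,j$ has zero perimeter and cannot fill the ball by Lemma \ref{l:dens}, so it is negligible. The phase $j$ has constant normal $e_n$, and Lemma \ref{l:dens} at the origin shows that it is $\{x_n>0\}$. By the same lemma there is $\eta_h\to0$, with $\eta_h\ge\e_h$, such that in the cylinder $\mathbf C=D_{1/2}\times(-\frac12,\frac12)$
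\[
u_h=i\ \text{ where }x_n\le-\eta_h,\qquad u_h=j\ \text{ where }x_n\ge\eta_h .
\]
Let $\chi_h$ be the characteristic function of $\{u_h=j\}$, let $\pi:\mathbf C\to D_{1/2}$ be the projection, and set
\[
\psi_h(y)=\eta_h-\int_{-\eta_h}^{\eta_h}\chi_h(y,t)\,dt .
\]
Then $|\psi_h|\le\eta_h$ and $\pi_\#D\chi_h=(-D\psi_h,\mathcal L^d)$, where $\mathcal L^d$ is the Lebesgue measure.

Choose $V^h$ with $V^h_j-V^h_i=w_h:=D\vphi^h_{ij}(e_n)$ and margin $c_0$. For small $a\in\R^d$, let $V^{h,a}$ be obtained by replacing $V^h_j$ with $V^h_i+D\vphi^h_{ij}(-a,1)$. It has margin $c_0/2$. Define
\[
m_{h,a}=\pi_\#\mu_{u_h,V^{h,a}},\qquad m_h=m_{h,0},\qquad F_h(z)=\vphi^h_{ij}(-z,1)-w_h\cdot(-z,1).
\]
We have $m_h(D_{1/2})\le C\e_h$. The functions $F_h$ vanish at $0$ with their gradient, and their second order Taylor polynomials at $0$ converge to a positive definite quadratic form $Q$. By homogeneity,
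\[
\big(D\vphi^h_{ij}(-a,1)-w_h\big)\cdot(-z,1)=F_h(a)+DF_h(a)\cdot(z-a).
\]
Since $\mu_{u_h,V^{h,a}}=\mu_{u_h,V^h}-(D\vphi^h_{ij}(-a,1)-w_h)\cdot D\chi_h$, we obtain
\begin{equation}\label{tilt}
0\le m_{h,a}=m_h-DF_h(a)\cdot D\psi_h+\big(DF_h(a)\cdot a-F_h(a)\big)\mathcal L^d .
\end{equation}
The maps $DF_h$ are diffeomorphisms near $0$, uniformly in $h$. Letting $DF_h(a)$ range over the sphere of radius $t$, we find $t_0>0$ such that
\begin{equation}\label{grad}
|D\psi_h|\le t^{-1}m_h+Ct\,\mathcal L^d\qquad\forall\,t\in(0,t_0].
\end{equation}

\medskip

\noindent{\it Step two}: We construct a Lipschitz approximation. Set $\lambda_h=\eta_h^{1/4}$. Let $G_h$ be the set of Lebesgue points $y\in D_{1/4}$ of $\psi_h$ such that $m_h(D_{y,r})\le\lambda_h^2r^d$ for all $r<1/4$. The weak maximal inequality gives $|D_{1/4}\setminus G_h|\le C\e_h/\lambda_h^2$. By \eqref{grad} with $t=\lambda_h$, we have $|D\psi_h|(D_{y,r})\le C\lambda_hr^d$ for $y\in G_h$ and $r<1/4$. The Poincar\'e inequality and the bound $|\psi_h|\le\eta_h$ then show that $\psi_h$ is $C\lambda_h$-Lipschitz on $G_h$. Extend it from $G_h$ to a $C\lambda_h$-Lipschitz function $g_h$ with $|g_h|\le\eta_h$.

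Taking densities in \eqref{grad} and optimizing in $t$ gives $|\nabla g_h|^2\le C\,dm_h/d\mathcal L^d$ a.e.\ on $G_h$. Hence
\[
\int_{D_{1/4}}|\nabla g_h|^2\le C\e_h .
\]

For a function $g$, let $u^g$ be the partition equal to $i$ below its graph and to $j$ above it. The set $J_{u_h}\setminus\{x\in\Gamma_{ij}:\nu_n(x)>0\}$ has measure at most $\e_h$. On almost every vertical segment of $\mathbf C$ which misses this set, $u_h$ jumps exactly once, at height $\psi_h$. Therefore
\begin{equation}\label{mismatch}
\big|\{u_h\ne u^{g_h}\}\cap\pi^{-1}(D_{1/4})\big|\le C\eta_h\e_h/\lambda_h^2=o(\e_h).
\end{equation}

Let $c_h$ be the mean of $g_h$ on $D_{1/4}$. Up to subsequences, $v_h=(g_h-c_h)/\sqrt{\e_h}$ converges to some $v$, weakly in $H^1(D_{1/4})$ and strongly in $L^2$. Also $(\psi_h-c_h)/\sqrt{\e_h}\to v$ in $L^1$. We may further assume that $m_h/\e_h\rightharpoonup m$ and $|\nabla v_h|^2\mathcal L^d\rightharpoonup\sigma$ as measures. Taking $a=\sqrt{\e_h}\,\xi$ in \eqref{tilt}, we get on $D_{1/4}$
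\begin{equation}\label{limit}
\e_h^{-1}m_{h,\sqrt{\e_h}\xi}\rightharpoonup m-\big(DQ(\xi)\cdot\nabla v-Q(\xi)\big)\mathcal L^d\qquad\forall\,\xi\in\R^d.
\end{equation}
These limits are nonnegative for every $\xi$, so $m\ge Q(\nabla v)\mathcal L^d$.

\medskip

\noindent{\it Step three}: We use minimality. Fix $\rho\in(\frac18,\frac14)$ with $\sigma(\pa D_\rho)=0$. Let $z\in H^1(D_{1/4})$ minimize $\int Q(\nabla z)$ among the functions equal to $v$ outside $D_\rho$. Choose Lipschitz functions $z_h\to z$ in $H^1$, so slowly that $\sqrt{\e_h}\|z_h\|_{W^{1,\infty}}\to0$. For small $\tau>0$ take a cutoff function $\zeta$, equal to $1$ on $D_\rho$ and supported in $D_{\rho+\tau}$, and set
\[
\hat g_h=c_h+\sqrt{\e_h}\big(\zeta z_h+(1-\zeta)v_h\big).
\]
Then $\|\hat g_h\|_{W^{1,\infty}}\to0$. By \eqref{mismatch} and Fubini's theorem there is $\rho_h\in(\rho+\tau,\rho+2\tau)$ such that $\pi^{-1}(\pa D_{\rho_h})$ meets $J_{u_h}$ in a null set, and the traces of $u_h$ and $u^{g_h}$ on it differ on a set of measure $o(\e_h)$. Replacing $u_h$ with $u^{\hat g_h}$ in $\pi^{-1}(D_{\rho_h})$ and using \eqref{null}, we find
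\[
m_h(D_\rho)\le\int_{D_{\rho_h}}F_h(\nabla\hat g_h)+o(\e_h).
\]
On the annulus $A_\tau=\overline{D_{\rho+2\tau}}\setminus D_\rho$ we have $z_h-v_h\to0$ in $L^2$. Hence
\[
m(D_\rho)\le\int_{D_\rho}Q(\nabla z)+C\sigma(A_\tau)+C\int_{A_\tau}|\nabla v|^2 .
\]
Letting $\tau\to0$ gives
\[
m(D_\rho)\le\int_{D_\rho}Q(\nabla z)\le\int_{D_\rho}Q(\nabla v)\le m(D_\rho).
\]
Thus in $D_\rho$ we have $m=Q(\nabla v)\mathcal L^d$, and $v=z$ solves an elliptic equation with constant coefficients. The limit in \eqref{limit} is then $Q(\nabla v-\xi)\mathcal L^d$ on $D_\rho$. Choosing $\xi=\nabla v(0)$, we deduce from \eqref{compar} and interior estimates that
\[
\limsup_h\e_h^{-1}\exc_{ij}(u_h,0,\theta)\le C\theta^{-d}\int_{D_\theta}|\nabla v-\nabla v(0)|^2\le C\theta^2 ,
\]
which is \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:reg}]
{\it Step one}: We show that there is $\e_1>0$ with the following property. Let $\bar u$ consist of two phases $i,j$ separated by a hyperplane, and let $u$ be a minimizer in $B_{x,r}$ with $|\{u\ne\bar u\}\cap B_{x,r}|\le\e_1r^n$. Then $\Sing(u)\cap B_{x,r/4}=\emptyset$.

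Let $e$ be the normal of the interface of $\bar u$ and take $V$ as in \eqref{compar}, so that $\mu_{\bar u,V}=0$. Replacing $u$ by $\bar u$ inside a suitable sphere of radius between $r/2$ and $r$, we get $\mu_{u,V}(B_{x,r/2})\le C\e_1r^d$. For small $\e_1$, Lemma \ref{l:decay} can then be iterated at each $y\in K_u\cap B_{x,r/4}$, and $\exc_{ij}(u,y,t)\to0$ as $t\to0$.

The rectifiable set $J_u\setminus\Gamma_{ij}$ thus has density zero at all these points, so it is $\H^d$-negligible in $B_{x,r/4}$. If $K_u$ meets this ball, only the phases $i,j$ are present there, and $E_j$ minimizes the elliptic functional $\int_{\pa^*E}\vphi_{ij}(\nu)\,d\H^d$. The boundary of such a set is smooth near every point where its excess tends to zero, see \cite{Almgren68,SS}. This proves the claim.

\medskip

\noindent{\it Step two}: We show that there is $\kappa\in(0,\frac12)$ such that, if $u$ is a minimizer in $B_{x,r}$ and $x\in K_u$, then $B_{y,\kappa r}\cap\Sing(u)=\emptyset$ for some $y\in K_u\cap B_{x,r/2}$.

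Otherwise there are minimizers $u_h$ in $B_1$, with $0\in K_{u_h}$, for which this fails with $\kappa=1/h$. A subsequence converges in $L^1$ to a partition, which is not constant in $B_{1/4}$ by Lemma \ref{l:dens}. Let $z\in B_{1/4}$ be an approximate jump point of the limit. For a small fixed $\rho$ and all large $h$, Step one applies to $u_h$ in $B_{z,\rho}$, and $K_{u_h}$ meets $B_{z,\rho/8}$. This is a contradiction.

\medskip

\noindent{\it Step three}: Let $B_{x,8R}\subset\Omega$ and $S=\Sing(u)\cap B_{x,R}$. For $t\le R$ let $M(t)$ be the $\H^d$-measure of $\{y\in K_u:\dist(y,S)<t\}$. By \eqref{ahlfors}, a maximal $2t$-separated subset of $S$ has cardinality comparable to $M(t)/t^d$. The balls of radius $t$ around its points are disjoint. By Step two, each of them contains a part of $K_u$ of measure at least $ct^d$ at distance at least $\kappa t/2$ from $S$. Hence $M(\kappa t/2)\le(1-c)M(t)$.

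Iterating, we find $M(t)\le C(t/R)^\delta R^d$ for some $\delta>0$. So $S$ is covered by $C(R/t)^{d-\delta}$ balls of radius $2t$, and the theorem follows.
\end{proof}

\section{Proof of Theorems \ref{t:main} and \ref{t:every}}\label{s:ex}

Let $\Sigma$ satisfy \eqref{assouad} with $s<d$, and let $\T$ be given by Lemma \ref{l:tri}. Constants now depend only on $n,s,C_0$ unless we say otherwise. We call a family $\A\subset\T$ \emph{sparse} if each connected component of its union consists of at most two simplices. The next lemma is the core of the construction.

\begin{lemma}\label{l:div}
There is $M$ such that for every sparse family $\A$ there is $Z:\T\to\R^n$ with $|Z|\le M$, $Z=0$ on $\A$, and
\[
\big(Z(T')-Z(T)\big)\cdot\nu_{TT'}=1
\]
for all adjacent $T,T'$ which are not both in $\A$.
\end{lemma}

\begin{proof}
We first join each $T_0\notin\A$ to infinity by a chain $T_0,T_1,\dots$ in $\T\setminus\A$, in which no simplex occurs more than $C$ times and
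\begin{equation}\label{john}
\diam(T_0\cup T_a)\le C\diam T_a\qquad\forall\,a .
\end{equation}
Fix $x\in T_0$. Lemma \ref{l:chain}(b) with $r=2^h\dist(x,\Sigma)$, $h=0,1,\dots$, gives a sequence of simplices, which we join successively by Lemma \ref{l:chain}(c), starting from $T_0$. The $h$-th portion of the resulting chain has bounded length. Its simplices have diameter comparable to $2^h\diam T_0$ and lie within distance $C2^h\diam T_0$ of $x$. So the chain has the required properties, except that it may enter $\A$.

A component $X$ of the union of $\A$ is compact and star-shaped. If $U$ is the open $t$-neighborhood of $X$, then $U\setminus X$ is connected, because $n\ge2$. It stays connected after removing the $(d-1)$-skeleton. For small $t$ it is covered by simplices which touch $X$ and are not in $\A$. Thus every passage of the chain through $X$ can be replaced by a detour of bounded length among these simplices. This only changes the constants.

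Now let $f$ be a face which belongs to some $T_0\notin\A$, and take the chain starting from $T_0$. Set $f_0=f$ and $f_a=T_{a-1}\cap T_a$ for $a\ge1$. If $f_a=f_{a+1}$ let $z_a=0$. Otherwise there is one edge of $T_a$ contained in all its faces other than $f_a$ and $f_{a+1}$. Let $z_a$ be the vector parallel to this edge whose flux into $T_a$ through $f_a$ is $\H^d(f)$. The same flux leaves through $f_{a+1}$, and none crosses the other faces. Since there are finitely many shapes,
\[
|z_a|\le C\,\H^d(f)\,(\diam T_a)^{-d}.
\]
Define $Z^f(T)=\sum_{a:\,T_a=T}z_a$. For adjacent $T,T'$, the number
\[
\H^d(T\cap T')\,\big(Z^f(T')-Z^f(T)\big)\cdot\nu_{TT'}
\]
is the sum of the fluxes entering $T$ and $T'$ through their common face. The contributions of consecutive simplices of the chain cancel. Hence the normal jump of $Z^f$ is $1$ across $f$ and $0$ across every other face.

Let $Z=\sum_fZ^f$. By \eqref{john}, the faces $f$ with $Z^f(T)\ne0$ belong to simplices contained in a ball of radius $C\diam T$. By Lemma \ref{l:chain}(a) their total area is at most $C(\diam T)^d$. So the series converges absolutely and $|Z|\le M$.
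\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
The construction depends on an integer $p\ge6$. Any fixed value is enough here, while a large one will be needed for Theorem \ref{t:every}.

\medskip

\noindent{\it Step one}: We define the phases. Color the simplices so that two distinct simplices have different colors if they touch a common simplex or are joined by a chain of at most $p$ steps. Each simplex is in conflict with at most $C(n,p)$ others, so a finite palette depending only on $n$ and $p$ suffices. We refine the coloring so that the color of a simplex determines its shape up to homothety.

For any colors $\alpha,\beta$, the simplices of color $\alpha$ or $\beta$ form a sparse family. Apply Lemma \ref{l:div} to it, multiply the field by $1+\sqrt n$, and round each value to a nearest point of $\mathbb Z^n$. Call the result $Z^{\alpha\beta}$. It vanishes on the simplices of colors $\alpha$ and $\beta$. Its normal jump is at least $1$ across every face, except those between a simplex of color $\alpha$ and one of color $\beta$. The empty family gives in the same way a field $V^*$ whose normal jumps are all at least $1$. These fields are bounded independently of $p$.

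The \emph{$q$-pattern} of $T$ is the family of colored simplices within $q$ steps of $T$, with $T$ marked, taken up to homothety. The \emph{label} of $T$ consists of its $p$-pattern and of the vectors $V^*(T)$ and $Z^{\alpha\beta}(T)$ for all $\alpha,\beta$. Only finitely many labels occur, even if $\Sigma$ varies among all the sets satisfying \eqref{assouad}. We number them $1,\dots,N$, and we let $u$ be equal on each simplex to its label.

Write $k\sim l$ if the labels $k,l$ occur on some adjacent simplices $T,T'$. The normal $\nu_{kl}:=\nu_{TT'}$ is determined by $k$ and $l$, because $T'$ is the only neighbor of $T$ with its color. The fields $V^*$ and $Z^{\alpha\beta}$ are functions of the label, and
\begin{equation}\label{sigma}
\sigma_{kl}:=(V^*_l-V^*_k)\cdot\nu_{kl}\ge1\qquad\text{if }k\sim l .
\end{equation}

We claim that for all $i\ne j$ there is a family of vectors $Y^{ij}=(Y^{ij}_k)$ with
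\begin{equation}\label{expose}
Y^{ij}_i=Y^{ij}_j=0,\qquad(Y^{ij}_l-Y^{ij}_k)\cdot\nu_{kl}\ge1\quad\text{if $k\sim l$ and $\{k,l\}\ne\{i,j\}$}.
\end{equation}
Let $\alpha,\beta$ be the colors of $i,j$. Suppose that $k\notin\{i,j\}$ has one of these colors and that its pattern shows an adjacent simplex of the other one. Then let $n_k$ be the outer unit normal of the corresponding face. In all other cases let $n_k=0$. Set $Y^{ij}_k=3Z^{\alpha\beta}_k-n_k$. If $k\sim l$ have colors $\alpha,\beta$, the jump in \eqref{expose} is the number of elements of $\{k,l\}\setminus\{i,j\}$. Otherwise it is at least $3-2$. This proves the claim.

\medskip

\noindent{\it Step two}: We construct provisional Wulff shapes. Let $w_{kl}=V^*_l-V^*_k$ and $R=1+\max_k|V^*_k|$. For $\e\in(0,1)$ define
\begin{gather*}
\mathcal K=\big\{V\in(\R^n)^N:\ |V_k|\le R\text{ for all }k,\ \ |(V_l-V_k)\cdot\nu_{kl}|\le\sigma_{kl}-\e\text{ for all }k\sim l\big\},\\
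W^0_{kl}=\{V_l-V_k:V\in\mathcal K\}+\overline{B_\e}.
\end{gather*}
Each $W^0_{kl}$ is a convex body, symmetric about $0$. We show that for small $\e$:
\begin{itemize}
\item[(1)] if $i\not\sim j$, then $w_{ij}$ is interior to $W^0_{ij}$;
\item[(2)] if $i\sim j$, then $w_{ij}\in W^0_{ij}$ and it maximizes $w\mapsto w\cdot\nu_{ij}$ on $W^0_{ij}$;
\item[(3)] the bodies $W^0_{kl}$ satisfy Definition \ref{d:ell}(ii), with margin $\e/2$.
\end{itemize}
Fix a small $t>0$ and consider $V=V^*-tY^{ij}$. By \eqref{sigma} and \eqref{expose} we have $V_j-V_i=w_{ij}$, $|V_k|<R$, and $0<(V_l-V_k)\cdot\nu_{kl}<\sigma_{kl}$ for all $k\sim l$ with $\{k,l\}\ne\{i,j\}$. If $i\not\sim j$, then $V\in\mathcal K$ for small $\e$, which gives (1).

If $i\sim j$, replace $V_j$ with $V_j-\e\nu_{ij}$. For small $\e$ the new family is in $\mathcal K$, so $w_{ij}\in W^0_{ij}$. Since $w\cdot\nu_{ij}\le\sigma_{ij}$ on $W^0_{ij}$, we get (2).

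Finally, write $w\in W^0_{ij}$ as $V_j-V_i+b$ with $V\in\mathcal K$ and $|b|\le\e$. Add $b/2$ to $V_j$ and subtract it from $V_i$. Every other difference changes by at most $\e/2$, and this proves (3).

\medskip

\noindent{\it Step three}: We make the tensions analytic. Call a symmetric convex body \emph{regular} if its support function is real analytic away from $0$ and satisfies Definition \ref{d:ell}(i). Regular bodies are dense among the symmetric ones in the Hausdorff distance, see \cite[Section 3.4]{Schneider}. We claim that each $W^0_{ij}$ can be approximated by regular bodies for which (1) or (2) still holds. This is clear for (1).

For (2), write $w=w_{ij}$ and $\nu=\nu_{ij}$. Intersect $W^0_{ij}$ with the two closed balls of radius $L$ centered at $\pm(w-L\nu)$. For large $L$ we get a symmetric body, close to $W^0_{ij}$, on which $x\cdot\nu$ is maximal only at $w$. If regular bodies $W'$ converge to it, their points of maximum $w'$ converge to $w$. The linear maps
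\[
x\mapsto x+\frac{x\cdot\nu}{w'\cdot\nu}\,(w-w')
\]
then converge to the identity, and they take $W'$ to regular bodies satisfying (2).

Choose such regular bodies $W_{kl}$ within distance $\e/8$ of $W^0_{kl}$, and let $\vphi_{kl}$ be their support functions. Given $w\in W_{ij}$, apply (3) to a nearest point of $W^0_{ij}$ and move $V_j$ by at most $\e/8$. We obtain Definition \ref{d:ell}(ii) with margin $\e/4$. Hence the system $(\vphi_{kl})$ is elliptic.

\medskip

\noindent{\it Step four}: We conclude. By (1), (2) and the smoothness of $\pa W_{kl}$, the family $V^*$ is a calibration, and for unit vectors $\nu$
\begin{equation}\label{tight}
\vphi_{kl}(\nu)=(V^*_l-V^*_k)\cdot\nu\quad\Longleftrightarrow\quad k\sim l\ \text{ and }\ \nu=\nu_{kl}.
\end{equation}
By Lemma \ref{l:chain}(a) the faces of $\T$ have locally finite total area, and $\H^d(\Sigma)=0$. So $u$ is a partition of $\R^n$ whose interfaces are, up to a null set, the faces of $\T$. By \eqref{tight} we have $\mu_{u,V^*}=0$, and $u$ is a minimizer by \eqref{null}.

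The relative interiors of the faces consist of regular points. At each point of the $(d-1)$-skeleton at least three simplices meet, and they have different colors, so the point is singular. Since $\Sigma$ has empty interior, it lies in the closure of the skeleton. This proves (a) and (b). The last assertion follows from these and Theorem \ref{t:reg}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:every}]
Fix $s'\in(s,d)$ with $s'>0$, and a self-similar Cantor set $\Sigma\subset B_1$ which is Ahlfors regular of dimension $s'$. It satisfies \eqref{assouad} with exponent $s'$. For a simplex $\Delta$, let $2\Delta$ be its dilation by the factor $2$ about the barycenter. Fix $T^*\in\T$ so far away that $2T^*\cap\overline{B_1}=\emptyset$, and call $T\in\T$ \emph{small} if $\diam T\le\diam T^*$. Constants may now depend on $\Sigma$ and $T^*$, but not on $p$.

We carry out the previous construction for this single set $\Sigma$, letting the color also record whether a simplex is small, and we take $u_0=u$. Call a partition $v$ of $\R^n$ \emph{calibrated} if $\mu_{v,V^*}=0$. Every solution of \eqref{plateau} is calibrated, by \eqref{null}. By \eqref{tight}, a calibrated partition has interfaces only between labels $k\sim l$, with normal $\nu_{kl}$. Hence \eqref{sigma} gives
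\begin{equation}\label{area}
\H^d(J_v\cap B_{x,r})\le(\Div V^*_v)(B_{x,r})\le Cr^d .
\end{equation}

Choose $\delta_0=\delta_0(n)>0$ so that, for every simplex $\Delta$, each convex set $P$ with
\begin{equation}\label{seed}
|P\cap\Delta|\ge\tfrac12|\Delta|,\qquad|P\cap(2\Delta\setminus\Delta)|\le\delta_0|\Delta|
\end{equation}
is contained in $2\Delta$. Let $\alpha$ be the color of a small simplex, and let $\Delta$ be a homothetic copy of that simplex. We call $\Delta$ a \emph{seed} of $v$ of color $\alpha$ if \eqref{seed} holds when $P$ is the set where $v$ has color $\alpha$. We will show that for large $p$ every seed produces many smaller ones.

\medskip

\noindent{\it Step one}: We set up a compactness argument. Let $p\to\infty$ along a sequence, and let $\Delta_p$ be a seed of color $\alpha_p$ of a calibrated partition $v_p$. After applying homotheties and passing to a subsequence, $\Delta_p=\Delta$ is fixed.

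By \eqref{area} and the isoperimetric inequality, $\sum_k|\{v_p=k\}\cap\Delta|^{d/n}\le C$. Hence some label $k_p$ of color $\alpha_p$ occupies a volume at least $c>0$ in $\Delta$. Choose $T_p\in\T$ with this label, and let $\T_p$ be the image of $\T$ under the homothety taking $T_p$ to $\Delta$. There are finitely many shapes, so by a diagonal argument we may assume that, for each $q$, the family of simplices of $\T_p$ within $q$ steps of $\Delta$ is eventually independent of $p$. Let $\T_\infty$ be the union of these families.

Consider a path of labels $k_p=l_0\sim l_1\sim\dots\sim l_q$ with $q\le p$. It lifts to a chain $\Delta=S_0,\dots,S_q$ in $\T_p$ with the same colors and normals. Indeed, if $S_a$ has the $(p-a)$-pattern prescribed by $l_a$, then its neighbor with the color of $l_{a+1}$ has the $(p-a-1)$-pattern prescribed by $l_{a+1}$.

Let $\varrho(k)$ be the distance of $k$ from $k_p$ in the graph $\sim$. If $\varrho(k)\le p/3$, let $\ell(k)$ be the end of the lift of a shortest path. It is the only simplex within $p/2$ steps of $\Delta$ with the color of $k$. It follows that, if $k\sim l$ and $\varrho(k),\varrho(l)\le p/3$, then $\ell(k)$ and $\ell(l)$ are adjacent, with normal $\nu_{kl}$.

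The function $\varrho\circ v_p$ has jumps of size at most $1$ and vanishes on a subset of $\Delta$ of measure at least $c$. By \eqref{area} and the Poincar\'e inequality it is bounded in $BV(B_R)$ for each $R$. The coarea formula, applied in balls of slowly diverging radius, gives $q_p\in[p/6,p/3]$ such that the perimeter of $X_p=\{\varrho\circ v_p>q_p\}$ tends to $0$ in every ball. Its volume also tends to $0$ in every ball.

Set $\tilde v_p=\ell\circ v_p$ outside $X_p$, and treat $X_p$ as one more phase. We have $|\{\varrho\circ v_p>q\}\cap B_R|\le C_R/q$. Together with \eqref{area}, this shows that along a subsequence the sets $\{\tilde v_p=T\}$ converge locally in measure to sets $P_T$, $T\in\T_\infty$, which form a Caccioppoli partition of $\R^n$, locally. For $T\in\T_\infty$, the set where $v_p$ has the color of $T$ in $\T_p$ agrees with $\{\tilde v_p=T\}$ outside $X_p$. So it converges to $P_T$ as well.

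\medskip

\noindent{\it Step two}: We prove that there is a homothety $H$ such that
\begin{equation}\label{rigid}
P_T=H(T)\quad\forall\,T\in\T_\infty,\qquad H(\Delta)\subset2\Delta,\qquad|H(\Delta)|\ge\tfrac12|\Delta| .
\end{equation}

First, each $P_T$ is convex. Fix a direction $e$ and a ball. The lines in direction $e$ which meet $\pa^*X_p$ inside the ball form a set whose measure tends to $0$. On almost every other line, either the chord in the ball lies in $X_p$, or the successive values of $\tilde v_p$ form a chain as in Lemma \ref{l:tri}(b). In both cases the value $T$ is taken on an interval, possibly empty. So for every $e$, almost every line in direction $e$ meets $P_T$ in an interval, up to a null set. A measurable set with this property is equivalent to a convex set, see \cite{Fusco}.

Next we identify the interfaces. At $\H^d$-a.e.\ point $x\in\pa^*P_T$, the partition blows up to two half-spaces occupied by $P_T$ and some $P_{T'}$, see \cite[Theorem 4.17]{AFP}. Apply Lemma \ref{l:div} in $\T_p$ with $\A=\{T,T'\}$, and consider the field equal to $Z\circ\tilde v_p$ outside $X_p$ and to $0$ on $X_p$. Up to an error which vanishes locally as $p\to\infty$, its divergence is $\H^d\res I_p$, where $I_p$ is the union of all the interfaces of $\tilde v_p$ except the one between $T$ and $T'$. Testing with a cutoff function gives
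\[
\limsup_p\H^d(I_p\cap B_{x,r})\le\frac{CM}r\,\big|B_{x,2r}\setminus(P_T\cup P_{T'})\big|=o(r^d)\qquad\text{as }r\to0 .
\]
Outside $I_p$, the reduced boundary of $\{\tilde v_p=T\}$ is negligible if $T$ and $T'$ are not adjacent, and has outer normal $\nu_{TT'}$ if they are. Passing to the limit in the derivatives of the characteristic functions, and then letting $r\to0$, we see that $T$ and $T'$ are adjacent and that $\nu_{TT'}$ is the outer normal to $P_T$ at $x$.

Thus each $P_T$ of positive measure is an intersection of half-spaces whose outer normals are among those of $T$, and across its facet with normal $\nu_{TT'}$ there is only $P_{T'}$. The set $P_\Delta$ satisfies \eqref{seed}, so it lies in $2\Delta$. Being bounded, it is a homothetic copy $H(\Delta)$.

Suppose that $P_T=H(T)$ and that $T'$ is adjacent to $T$ along the face $f$. The facet of $P_{T'}$ with normal $\nu_{T'T}$ contains $H(f)$ and is contained in $\pa P_T$, so it equals $H(f)$. This determines the other $n$ half-spaces, and $P_{T'}=H(T')$. By induction along chains we obtain \eqref{rigid}.

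In particular, for fixed $q$ and large $p$ in the subsequence, $H(T)$ is a seed of $v_p$, with the color of $T$, for every $T\in\T_p$ within $q$ steps of $\Delta$ which is the image of a small simplex.

\medskip

\noindent{\it Step three}: We show that seeds reproduce. For a simplex $\Delta$, let $B(\Delta)$ be the closed ball of radius $\Lambda\diam\Delta$ about its barycenter, where $\Lambda=\Lambda(n)$ is fixed below. Let $\lambda\in(0,\frac14)$.

Given a small $T\in\T$, let $\xi$ be a point of $\Sigma$ nearest to it. By Ahlfors regularity, $\Sigma\cap B_{\xi,\diam T}$ contains $m$ points at mutual distance at least $(3\Lambda+1)\lambda\diam T$, where $m\ge c\lambda^{-s'}$ is independent of $T$. Apply Lemma \ref{l:chain}(b) at these points with $r=\frac\lambda2\diam T$. We get small simplices $T_1,\dots,T_m$ with
\[
c\lambda\diam T\le\diam T_a\le\lambda\diam T,
\]
whose barycenters are at mutual distance at least $3\Lambda\lambda\diam T$. They lie within distance $C_1\diam T$ of $T$, with $C_1=C_1(n)$, and we fix $\Lambda=4C_1+4$. By Lemma \ref{l:chain}(c) they are within $q(\lambda)$ steps of $T$.

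We claim that, for $p$ large depending on $\lambda$, every seed $\Delta$ of every calibrated partition has $m$ \emph{children}. By this we mean seeds $\Delta_1,\dots,\Delta_m$ of different colors such that
\begin{equation}\label{children}
\begin{gathered}
c\lambda\diam\Delta\le\diam\Delta_a\le2\lambda\diam\Delta,\qquad B(\Delta_a)\subset B(\Delta),\\
\dist\big(B(\Delta_a),B(\Delta_b)\big)\ge\tfrac12\Lambda\lambda\diam\Delta\quad\text{for }a\ne b .
\end{gathered}
\end{equation}
Otherwise we apply Steps one and two to a sequence of counterexamples. Take the $m$ simplices associated with $T_p$, move them to $\T_p$, and apply $H$. By \eqref{rigid} the ratio of $H$ lies in $[\frac12,2]$. So for large $p$ we obtain children of $\Delta$, a contradiction.

We also need a first seed inside $B_1$. Fix a small $T^\circ\in\T$ with $B(T^\circ)\subset B_1$. Let $v_p$ be any solutions of \eqref{plateau}. They agree with the datum on $2T^*$, so $T^*$ is a seed for large $p$. In Step one we can take $\Delta=T_p=T^*$. Then $P_\Delta=T^*$, and $H$ is the identity. It follows that, for all large $p$, the simplex $T^\circ$ is a seed of every solution.

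\medskip

\noindent{\it Step four}: We estimate the dimension. Fix $\lambda$ so small that $m\ge3$ and
\[
\gamma:=\frac{\log m}{\log(1/(c\lambda))}\ge s ,
\]
with $c$ as in \eqref{children}. This is possible because $s'>s$. Then fix $p$ as in Step three, and let $v$ solve \eqref{plateau}.

Start from $T^\circ$ and choose children repeatedly. The balls $B(\Delta)$ define a Cantor set $X\subset B_1$. Every neighborhood of a point of $X$ contains at least three phases of $v$ with positive measure, so $X\subset\Sing(v)$.

Give mass $m^{-h}$ to each ball of generation $h$. Let $A\subset X$ have diameter $t>0$, and let $h$ be the last generation in which one ball contains $A$. Then $A$ meets two balls of the next generation, and \eqref{children} gives $t\ge c(\lambda)(c\lambda)^h$. Hence the mass of $A$ is at most $m^{-h}\le C(\lambda)t^\gamma$. By the mass distribution principle, $\dim_\H X\ge\gamma\ge s$.
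\end{proof}

\end{document}
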